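\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calU}{\mathcal{U}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}

\title[Uniformization of complete spherical CR manifolds]{Uniformization of complete spherical CR manifolds with non-negative Tanaka--Webster scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the developing map of a complete spherical CR manifold of dimension at least five with non-negative Tanaka--Webster scalar curvature is injective. This is the CR counterpart of the Liouville theorem of Schoen and Yau. It requires no other bound on the geometry, and it is false in dimension three. We derive it from a local result: a lower bound for the scalar curvature alone bounds from below the radius on which the developing map is injective. As applications, we reduce the construction of complete contact forms of constant non-negative scalar curvature on spherical CR manifolds to the singular CR Yamabe problem on the sphere, and we prove a positive mass theorem for spherical CR manifolds with arbitrary ends.
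\end{abstract}

\maketitle

\section{Introduction}

A basic question about complete metrics with constant scalar curvature is which non-compact manifolds can carry them. In the locally conformally flat case, the starting point is the Liouville theorem: a conformal immersion into the sphere of a complete manifold with non-negative scalar curvature is injective. This theorem turns an abstract manifold into a quotient of a domain, and the Yamabe equation on it into the singular Yamabe problem on the sphere. Schoen and Yau~\cite{SY88} proved it in dimension at least seven, and in lower dimensions under further hypotheses. The remaining cases were settled more than thirty years later by Lesourd, Unger, and Yau~\cite{LUY} and Chodosh and Li~\cite{CL24}, by means of minimal hypersurfaces and soap bubbles.

We study the corresponding question in CR geometry. Throughout, a contact form $\theta$ on a strictly pseudoconvex CR manifold of dimension $2n+1$ is called \emph{complete} if its Carnot--Carath\'eodory distance is complete. This holds in particular if the Riemannian Webster metric is complete. We write $R_\theta$ for the Tanaka--Webster scalar curvature and $\theta_S$ for the standard contact form on $S^{2n+1}$.

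Complete contact forms with constant $R_\theta$ have been constructed on the complement of a closed set $\Lambda\subset S^{2n+1}$ in a number of cases. They have the form $w^{2/n}\theta_S$, where $w>0$ solves the \emph{singular CR Yamabe equation}
\begin{equation}\label{eq:singular}
\begin{cases}
(2+2/n)\Delta_b w+R_{\theta_S}w=\kappa\, w^{1+2/n} & \text{on } S^{2n+1}\setminus\Lambda,\\
w(x)\to\infty & \text{as } x\to\Lambda,
\end{cases}
\end{equation}
with $\kappa\in\bbR$. Examples are due to Nayatani~\cite{Nay99}, Afeltra~\cite{Afe20}, and Guidi, Maalaoui, and Martino~\cite{GMM24}. Case and Takeuchi~\cite{CT26} found infinitely many non-homothetic solutions when $\Lambda$ is a real or complex sphere of small dimension. Chanillo and Yang~\cite{CY25} showed that $\dim_H\Lambda\le n$ when $\kappa\ge0$, where $\dim_H$ denotes Hausdorff dimension for the Carnot--Carath\'eodory distance.

It is natural to ask whether every complete contact form with constant $R_\theta\ge0$ on a spherical CR manifold arises in this way. The essential point is the injectivity of the developing map, which has been studied for compact manifolds. Following unpublished work of Z.~Li, Cheng, Chiu, and Yang~\cite{CCY14} proved injectivity for compact spherical CR manifolds with positive CR Yamabe constant when $n\ge3$, and when $n=2$ under an integrability condition on the Green function. See \cite{CY25} for a result in dimension three and \cite{Che26} for a recent survey. To our knowledge, no such theorem was known for general complete manifolds in any dimension.

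Our main result answers the question in all dimensions in which the answer is affirmative. By a \emph{CR immersion} we mean a CR map that is a local diffeomorphism.

\begin{theorem}\label{thm:main}
Let $N$ be a connected strictly pseudoconvex CR manifold of dimension $2n+1\ge5$ that admits a complete contact form $\theta$ with $R_\theta\ge0$. Then every CR immersion $\Phi\colon N\to S^{2n+1}$ is injective.
\end{theorem}

Nothing is assumed about the torsion, the rest of the curvature, the volume growth, or the topology of $N$. The statement is false for $n=1$; see Proposition~\ref{prop:example}. We deduce it from the following local theorem, which also allows negative curvature. Here $B(o,\ell)$ is the open Carnot--Carath\'eodory ball of $\theta$.

\begin{theorem}\label{thm:local}
For each $n\ge2$ there is a constant $c_n>0$ with the following property. Let $(N,\theta)$ be a connected pseudo-Hermitian manifold of dimension $2n+1$ and let $\Phi\colon N\to S^{2n+1}$ be a CR immersion. If $B(o,\ell)$ has compact closure and $R_\theta\ge-\ell^{-2}$ on $B(o,\ell)$, then $\Phi$ is injective on $B(o,c_n\ell)$.
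\end{theorem}

For instance, on a complete spherical CR manifold with $n\ge2$ and $R_\theta\ge-1$, every non-contractible horizontal loop with trivial holonomy has length at least $c_n$.

We outline the proof. If $\Phi(p)=\Phi(p')$, we send this point to infinity by a Cayley transform and obtain a flat structure in which $p$ and $p'$ are ends. There is a bounded function $v$, harmonic for the flat structure, that tends to $1$ at $p$ and to $0$ at $p'$. It is a local version of the quotient of Green functions used in \cite{SY88,CCY14}. As in those papers, the aim is to show that $v$ is constant, or in our case nearly so. The argument of \cite{CCY14} takes place on the universal cover of a compact manifold, where the geometry is uniformly bounded. We have no such control, and we replace it with three ingredients.

The first is a refined Kato inequality, in the spirit of Stein and Weiss~\cite{SW60}, for the matrix $(Z_\alpha\bar Z_\beta v)$. It holds when $n\ge2$. The second is the observation that the distance function of $\theta$ has bounded flat gradient wherever the conformal factor is bounded. Consequently a subharmonic function supported in a sublevel set of the conformal factor can be transplanted to a whole ball of the Heisenberg group, however complicated $N$ is elsewhere. This requires $\Phi$ to be injective at some definite scale. The third is a point selection that provides such a scale. Together they give a gradient estimate for $v$ that improves as the ball grows.

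Our first application describes all complete spherical CR manifolds with $R_\theta\ge0$ in terms of domains.

\begin{theorem}\label{thm:structure}
Let $N$ be a connected spherical CR manifold of dimension $2n+1\ge5$ with a complete contact form $\theta$ satisfying $R_\theta\ge0$. Then $N$ is CR diffeomorphic to $\Omega/\Gamma$, where $\Omega=S^{2n+1}\setminus\Lambda$ is a simply connected domain and $\Gamma\cong\pi_1(N)$ is a discrete subgroup of $PU(n+1,1)$. Moreover:
\begin{enumerate}
\item the lift of $\theta$ is $w^{2/n}\theta_S$ with $w(x)\to\infty$ as $x\to\Lambda$, so that $w$ solves \eqref{eq:singular} if $R_\theta$ is constant;
\item $\dim_H\Lambda\le n$;
\item $\pi_k(N)=0$ for $2\le k\le n-1$.
\end{enumerate}
\end{theorem}

The bound in (2) is that of Chanillo and Yang~\cite{CY25}; we include a short proof in the form needed here. Both (2) and (3) are sharp. The theorem applies in particular to compact manifolds, so the hypothesis on the developing map that \cite{CT26} imposes in dimension five always holds.

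The second application is a positive mass theorem. For spherical CR manifolds obtained by blowing up a point of a compact manifold, such theorems are proved in \cite{CCY14,CC22}. We allow any number of further ends, subject only to completeness. The contact form $\Theta$ and the gauge $\|\cdot\|$ on the Heisenberg group $\bbH$ are defined in Section~\ref{sec:CR}.

\begin{theorem}\label{thm:mass}
Let $(N,\theta)$ be as in Theorem~\ref{thm:structure}. Suppose that an open subset of $N$ is CR diffeomorphic to $\{\xi\in\bbH:\|\xi\|>a\}$ and that on this set
\[
\theta=u^{2/n}\Theta,\qquad u=1+m\|\xi\|^{-2n}+o(\|\xi\|^{-2n})\quad(\|\xi\|\to\infty).
\]
Then $m\ge0$. If $m=0$, then $(N,\theta)$ is isomorphic to $(\bbH,\Theta)$.
\end{theorem}

The paper is arranged as follows. Section~\ref{sec:CR} fixes notation and recalls potential theory on the Heisenberg group. Section~\ref{sec:Kato} proves the Kato inequality. Section~\ref{sec:sublevel} studies sublevel sets of the conformal factor, and Section~\ref{sec:gradient} derives the gradient estimate. Theorems~\ref{thm:main} and~\ref{thm:local} are proved in Section~\ref{sec:proof}, and the applications in Section~\ref{sec:applications}. Section~\ref{sec:examples} contains the examples that show sharpness.

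\section{CR geometry}\label{sec:CR}

Unless stated otherwise, $n\ge2$, and $c$ and $C$ denote positive constants that depend only on $n$.

\subsection{Pseudo-Hermitian manifolds}

Let $N$ be a connected strictly pseudoconvex CR manifold. A \emph{contact form} is a real one-form $\theta$ whose kernel is the horizontal bundle $\Rea T^{1,0}N$ and whose Levi form $d\theta(\cdot,J\cdot)$ is positive definite. The pair $(N,\theta)$ is a \emph{pseudo-Hermitian manifold}. The \emph{Carnot--Carath\'eodory distance} $d$ is the infimum of the lengths of horizontal curves, measured with the Levi form. It is a length metric that induces the topology of $N$. By the Hopf--Rinow theorem for length spaces, $\theta$ is complete if and only if every ball has compact closure.

Let $\Delta_b$ be the non-negative sub-Laplacian of $\theta$. The scalar curvature transforms by~\cite{JL87}
\begin{equation}\label{eq:transformation}
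R_{u^{2/n}\theta}=u^{-1-2/n}\bigl[(2+2/n)\Delta_bu+R_\theta u\bigr].
\end{equation}
Replacing $\theta$ by $a^2\theta$, with $a>0$ constant, multiplies distances by $a$ and the scalar curvature by $a^{-2}$.

The manifold $N$ is \emph{spherical} if it is locally CR diffeomorphic to $S^{2n+1}$. Any CR immersion of a connected open subset of $S^{2n+1}$ into $S^{2n+1}$ is the restriction of an element of $PU(n+1,1)$. Hence the universal cover of a spherical CR manifold admits a CR immersion into $S^{2n+1}$, called the \emph{developing map}; see \cite{BS76}.

\subsection{The Heisenberg group}

Let $\bbH=\bbR\times\bbC^n$ with the product $(t,z)(t',z')=(t+t'+2\Ima(z\cdot\bar z'),z+z')$, and put $Q=2n+2$. We use the left-invariant vector fields
\[
T=\frac{\partial}{\partial t},\qquad Z_\alpha=\frac{\partial}{\partial z^\alpha}+i\bar z^\alpha T,\qquad X_\alpha=Z_\alpha+\bar Z_\alpha,\qquad Y_\alpha=i(Z_\alpha-\bar Z_\alpha).
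\]
They satisfy $[Z_\alpha,Z_\beta]=0$ and $[Z_\alpha,\bar Z_\beta]=-2i\delta_{\alpha\beta}T$. The contact form
\[
\Theta=\frac14\Bigl(dt+i\sum_\alpha(z^\alpha d\bar z^\alpha-\bar z^\alpha dz^\alpha)\Bigr)
\]
has $R_\Theta=0$ and makes the $X_\alpha$ and $Y_\alpha$ orthonormal. Write $\nabla$ for the horizontal gradient and
\[
\Delta=-\Delta_b=\sum_\alpha(X_\alpha^2+Y_\alpha^2)=2\sum_\alpha(Z_\alpha\bar Z_\alpha+\bar Z_\alpha Z_\alpha).
\]
For real $f$ we have $|\nabla f|^2=4\sum_\alpha|Z_\alpha f|^2$. The words \emph{harmonic}, \emph{subharmonic} ($\Delta f\ge0$), and \emph{superharmonic} always refer to $\Delta$. Integrals and the measure $|\cdot|$ of sets are taken with respect to Lebesgue measure. \emph{Lipschitz} refers to the Carnot--Carath\'eodory distance.

The gauge $\|(t,z)\|=(t^2+|z|^4)^{1/4}$ defines a metric $\|\xi^{-1}\zeta\|$ on $\bbH$~\cite{Cyg81}, comparable to the Carnot--Carath\'eodory distance. We denote its open balls by $K(\xi,r)$; they have measure $Cr^Q$. The gauge has horizontal gradient of length at most $1$, and a multiple of $\|\cdot\|^{-2n}$ is the fundamental solution of $-\Delta$.

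We use the following standard facts; see \cite{FS74,BLU07}. If $\eta$ is Lipschitz with compact support, then
\begin{equation}\label{eq:Sobolev}
\|\eta\|_{L^{2Q/(Q-2)}}\le C\|\nabla\eta\|_{L^2}.
\end{equation}
If $f$ is harmonic, or is non-negative, locally Lipschitz, and subharmonic, near $\supp\eta$, then
\begin{equation}\label{eq:Caccioppoli}
\int\eta^2|\nabla f|^2\le4\int |f|^2|\nabla\eta|^2.
\end{equation}
If $f$ is continuous and subharmonic on $K(\xi,r)$ and $0\le f\le M$, then
\begin{equation}\label{eq:mean}
f(\xi)\le Cr^{-Q}\int_{K(\xi,r)}f,\qquad \int_{K(\xi,r/2)}\Delta f\le Cr^{2n}\bigl(M-f(\xi)\bigr).
\end{equation}
In the second inequality $\Delta f$ is a non-negative measure. That inequality follows from the Riesz representation of $M-f$, since the Green function of $K(\xi,r)$ with pole $\xi$ is a multiple of $\|\xi^{-1}\cdot\|^{-2n}-r^{-2n}$.

\subsection{CR immersions into the sphere}\label{subsec:immersion}

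Let $(N,\theta)$ be a pseudo-Hermitian manifold with a CR immersion $\Phi\colon N\to S^{2n+1}$. Choose a point $\infty\in S^{2n+1}$ and a Cayley transform $S^{2n+1}\setminus\{\infty\}\to\bbH$. We call the points of the closed discrete set $\Phi^{-1}(\infty)$ \emph{poles}, and we write $N'$ for its complement. Composition gives a CR immersion $\Psi\colon N'\to\bbH$. We use $\Psi$ to pull back to $N'$ the coordinates, the vector fields, the operators $\nabla$ and $\Delta$, and Lebesgue measure. Write
\[
\theta=u^{2/n}\Psi^*\Theta,\qquad \rho=u^{1/n}.
\]
The $\theta$-length of a horizontal curve $\gamma$ in $N'$ is $\int\rho|\gamma'|$. Hence
\begin{equation}\label{eq:distance}
|\nabla d(x,\cdot)|\le\rho\quad\text{almost everywhere on }N'.
\end{equation}
By \eqref{eq:transformation}, for $\kappa\ge0$,
\begin{equation}\label{eq:super}
R_\theta\ge-\kappa\quad\Longrightarrow\quad\Delta u\le\kappa u^{1+2/n}.
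\end{equation}
Under the Cayley transform, $\theta_S$ becomes a constant multiple of $|t+i(1+|z|^2)|^{-2}\Theta$. Thus $\rho$ is comparable to $\|\Psi\|^{-2}$ near each pole.

We are free to compose $\Psi$ with a left translation and with a dilation $(t,z)\mapsto(a^2t,az)$. The dilation multiplies gauge distances by $a$ and $\rho$ by $a^{-1}$. For any given $x\in N'$ we may therefore assume that $\Psi(x)=0$ and $u(x)=1$.

\section{A Kato inequality}\label{sec:Kato}

The length of the horizontal gradient of a harmonic function on $\bbH$ need not be subharmonic; see \cite{Gar22}. We work instead with the matrix
\[
H=(H_{\alpha\beta}),\qquad H_{\alpha\beta}=Z_\alpha\bar Z_\beta h,
\]
and its Hilbert--Schmidt norm $|H|$. Put
\[
q=\frac{2n-2}{2n-1},\qquad\text{so that}\qquad \frac{2q}{n}<1.
\]

\begin{proposition}\label{prop:Kato}
Let $n\ge2$ and let $h$ be a real harmonic function on an open subset of $\bbH$. Then the entries of $H$ are harmonic, $|Th|\le|H|$, and $\Delta|H|^q\ge0$ wherever $H\ne0$.
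\end{proposition}

\begin{proof}
We have $[\Delta,Z_\alpha]=8iTZ_\alpha$ and $[\Delta,\bar Z_\beta]=-8iT\bar Z_\beta$. So $Z_\alpha\bar Z_\beta$ commutes with $\Delta$, and the entries of $H$ are harmonic. Write
\[
H=B-i\tau I,\qquad B_{\alpha\beta}=\tfrac12(Z_\alpha\bar Z_\beta+\bar Z_\beta Z_\alpha)h,\qquad\tau=Th.
\]
The matrix $B$ is Hermitian with trace $\Delta h/4=0$. Hence $|H|^2=|B|^2+n\tau^2\ge\tau^2$. Each eigenvalue $b$ of $B$ satisfies $b^2\le\frac{n-1}{n}|B|^2$. Since $H$ is normal and $n\ge2$, its operator norm satisfies
\begin{equation}\label{eq:op}
\|H\|_{\mathrm{op}}^2\le\frac{n-1}{n}|B|^2+\tau^2\le\frac{n-1}{n}|H|^2.
\end{equation}

The tensor $P_{\gamma\alpha\beta}=Z_\gamma H_{\alpha\beta}$ is symmetric in $\gamma$ and $\alpha$. An orthonormal basis of the trace-free Hermitian matrices, together with $-iI/\sqrt n$, is a unitary basis of all complex matrices, and the components of $H$ in this basis are real. It follows that
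\[
|\nabla H|^2=4|P|^2,\qquad |H|\,Z_\gamma|H|=\sum_{\alpha,\beta}P_{\gamma\alpha\beta}\overline{H_{\alpha\beta}}.
\]
At a point where $H\neq0$, choose a unit vector $e\in\bbC^n$ with $\sum_\gamma\bar e_\gamma Z_\gamma|H|=\frac12\bigl|\nabla|H|\bigr|$. Put $E_{\gamma\alpha\beta}=\frac12(e_\gamma H_{\alpha\beta}+e_\alpha H_{\gamma\beta})$. The symmetry of $P$ gives $\frac12|H|\bigl|\nabla|H|\bigr|=\langle P,E\rangle$. By \eqref{eq:op},
\[
|E|^2=\frac12|H|^2+\frac12\sum_\beta\Bigl|\sum_\alpha\bar e_\alpha H_{\alpha\beta}\Bigr|^2\le\frac{2n-1}{2n}|H|^2.
\]
Therefore $|\nabla H|^2\ge\frac{2n}{2n-1}\bigl|\nabla|H|\bigr|^2=(2-q)\bigl|\nabla|H|\bigr|^2$. As $H$ is harmonic,
\[
\Delta|H|^q=q|H|^{q-2}\Bigl(|\nabla H|^2-(2-q)\bigl|\nabla|H|\bigr|^2\Bigr)\ge0.\qedhere
\]
\end{proof}

\section{Sublevel sets of the conformal factor}\label{sec:sublevel}

In this section and the next we work in the setting of Section~\ref{subsec:immersion}.

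\begin{definition}
A point $y\in N$ is \emph{admissible} if $B(y,1)$ has compact closure, $R_\theta\ge-1$ on $B(y,1)$, and $\Phi$ is injective on $B(y,1)$. A ball $B(y,\ell)$ is \emph{tame} if it has compact closure, all its points are admissible, and $R_\theta\ge-1/\ell$ on it.
\end{definition}

A ball of smaller radius contained in a tame ball is tame. A tame ball stays tame when $\theta$ is replaced by $a^2\theta$ with $a\ge1$. For $x\in N'$, define a function on $N'$ by
\[
\sigma_x=\max\bigl\{d(x,\cdot),\ \|\Psi(x)^{-1}\Psi(\cdot)\|\bigr\}.
\]
If $B(x,\ell)$ has compact closure, then $\{\sigma_x\le s\}$ is a compact subset of $N'$ for $s<\ell$.

\subsection{Volume and diameter}

\begin{lemma}\label{lem:volume}
Let $y$ be admissible and let $x\in N'\cap B(y,1/2)$ satisfy $u(x)\le1$. Then $|\{\sigma_x<r\}|\ge cr^Q$ for $0<r<1/2$.
\end{lemma}

\begin{proof}
We may assume that $\Psi(x)=0$. The set $U=\{\sigma_x<1/2\}$ lies in $B(y,1)$, so $\Psi$ identifies it with an open subset of $\bbH$. On $U$ let
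\[
f=\bigl(\tfrac32-u+\tfrac12|z|^2\bigr)_+.
\]
Then $0\le f\le2$ and $f(x)\ge1/2$. Where $f>0$ we have $u<2$, so \eqref{eq:super} gives $\Delta f\ge-4+2n\ge0$. Hence $f$ is subharmonic. By \eqref{eq:distance}, $|\nabla\sigma_x|\le2$ almost everywhere on $\{f>0\}$.

For $r/2\le s'<s\le r$, let $\eta$ be the piecewise linear function of $\sigma_x$ that equals $1$ for $\sigma_x\le s'$ and $0$ for $\sigma_x\ge s$. It has compact support in $U$. For $k\ge1$, apply \eqref{eq:Sobolev} to $\eta f^k$ and \eqref{eq:Caccioppoli} to $f^k$ to obtain
\[
\|f^k\|_{L^{2Q/(Q-2)}(\{\sigma_x<s'\})}\le\frac{C}{s-s'}\|f^k\|_{L^2(\{\sigma_x<s\})}.
\]
Moser iteration now gives $f(x)^2\le Cr^{-Q}\int_{\{\sigma_x<r\}}f^2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:chart}
There is $c_0=c_0(n)\in(0,1/4)$ with the following property. Let $y\in N'$ be admissible, let $\lambda>u(y)$, and put $r=c_0\lambda^{-1/n}$. Then the connected component $W$ of
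\[
\{u<\lambda\}\cap\Psi^{-1}\bigl(K(\Psi(y),r)\bigr)
\]
that contains $y$ lies in $B(y,1/2)$.
\end{lemma}

\begin{proof}
After a dilation, $\lambda=1$ and $r=c_0$. Suppose that $W\not\subset B(y,1/2)$. Since $W$ is connected, for each integer $j$ with $0\le j<1/(4r)$ there is $x_j\in W$ with $d(y,x_j)=2jr$. The sets $\{\sigma_{x_j}<r\}$ are disjoint and lie in $B(y,1)$. Their images under $\Psi$ are therefore disjoint, and they lie in $K(\Psi(y),2r)$. Lemma~\ref{lem:volume} gives $cr^Q/(4r)\le Cr^Q$, which is false if $c_0$ is small.
\end{proof}

In particular, $\overline W$ is a compact subset of $N'$ on which $\Psi$ is injective. A point of $\overline W\setminus W$ that lies over $K(\Psi(y),r)$ satisfies $u=\lambda$.

\subsection{A set on which a harmonic function is almost constant}

The next lemma is the main step. It serves as a maximum principle at infinity.

\begin{lemma}\label{lem:increment}
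Given $\lambda\ge1$, $M>0$, and $b>0$, there is $A=A(n,\lambda,M,b)$ with the following property. Let $L$ be a positive integer, let $y\in N'$, and suppose that $B(y,L+1)$ is tame. On $\calU=\{\sigma_y<L+1\}$, let $h$ be a harmonic function with $|h|\le10$, and let $F$ be a continuous function with $F\le M$ and $F(y)\ge4b$. Assume that on the set $\{F>0\}$ the function $F$ is smooth and
\[
u<\lambda,\qquad\Delta F\ge-b(L+1)^{-2}.
\]
Then there is a Lipschitz function $\eta\colon\calU\to[0,1]$ with compact support contained in $\{F\ge b\}$ such that
\begin{equation}\label{eq:eta}
\int\eta^4\ge\frac1A,\qquad\int|\nabla\eta|^2\le A,\qquad\int\eta^2|\nabla h|^2\le\frac AL.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\Psi(y)=0$. Set
\[
G=F+\frac b2\Bigl(\frac{h^2}{100}+\frac{|z|^2}{(L+1)^2}\Bigr).
\]
Then $F\le G\le F+b$ on $\calU$. Since $\Delta|z|^2=4n$, we have
\begin{equation}\label{eq:DeltaG}
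\Delta G\ge\frac b{100}|\nabla h|^2\quad\text{on }\{F>0\}.
\end{equation}
Let $M_j$ be the maximum of $G$ on the compact set $\{\sigma_y\le j\}$. Then $4b\le M_0\le\dots\le M_L\le M+b$, so there is $j<L$ with
\[
M_{j+1}-M_j\le\frac{M+b}{L}.
\]
Choose $x$ with $\sigma_y(x)\le j$ and $G(x)=M_j$. Then $x$ is admissible, and $u(x)<\lambda$ because $F(x)\ge3b$. Let $r=c_0\lambda^{-1/n}<1$ and $\xi=\Psi(x)$, and let $W$ be the component given by Lemma~\ref{lem:chart} at $x$. We have $\overline W\subset\{\sigma_y\le j+1\}$.

Identify $W$ with its image in $K(\xi,r)$, and define
\[
\widetilde G=\max\{G,2b\}\ \text{ on }W,\qquad\widetilde G=2b\ \text{ on }K(\xi,r)\setminus W.
\]
On the compact set $\overline W\cap\{G\ge2b\}$ we have $F\ge b$, and hence $u<\lambda$. The part of this set that lies over $K(\xi,r)$ is therefore contained in $W$ and is relatively closed in $K(\xi,r)$. Outside this part $\widetilde G=2b$. Thus $\widetilde G$ is locally Lipschitz and subharmonic on the whole ball $K(\xi,r)$, with $2b\le\widetilde G\le M_{j+1}$ and $\widetilde G(\xi)=M_j$. By \eqref{eq:DeltaG} and the second inequality in \eqref{eq:mean},
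\[
\frac b{100}\int_{K(\xi,r/2)\cap\{\widetilde G>2b\}}|\nabla h|^2\le Cr^{2n}\,\frac{M+b}{L}.
\]

Choose a cutoff function $\chi$ with $0\le\chi\le1$ and $|\nabla\chi|\le C/r$ that equals $1$ on $K(\xi,r/4)$ and is supported in $K(\xi,r/2)$. Put
\[
\eta=\chi\cdot\min\bigl\{1,(\widetilde G-2b)/b\bigr\}.
\]
This function has compact support in $W\cap\{F\ge b\}$, and we extend it by zero to $\calU$. The third inequality in \eqref{eq:eta} has just been proved. The second follows from \eqref{eq:Caccioppoli} applied to $\widetilde G$ and $\chi$. For the first, apply the first inequality in \eqref{eq:mean} to $(\widetilde G-3b)_+$ on $K(\xi,r/4)$:
\[
b\le Cr^{-Q}(M+b)\,\bigl|K(\xi,r/4)\cap\{\widetilde G>3b\}\bigr|.
\]
Since $\eta=1$ on the set on the right-hand side, the proof is complete.
\end{proof}

\section{Gradient estimate}\label{sec:gradient}

For a real harmonic function $h$ on an open subset of $N'$, put
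\[
\calD h=\rho^{-1}\max\bigl\{|\nabla h|,\ |H|^{1/2}\bigr\}.
\]
The quantities $|\nabla h|/\rho$ and $|H|/\rho^2$ do not change when $\Psi$ is composed with a translation or a dilation. Replacing $\theta$ by $a^2\theta$ divides $\calD h$ by $a$.

We first show that a bound for $\calD h$ on a large tame ball improves at the center. In the next two lemmas we assume:
\begin{equation}\label{eq:hyp}
\begin{gathered}
x\in N',\quad B(x,\ell)\text{ is tame},\quad h\text{ is harmonic on }B(x,\ell)\cap N',\\
|h|\le10\quad\text{and}\quad\calD h\le2\quad\text{on }B(x,\ell)\cap N'.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:Hessian}
For each $\varepsilon\in(0,1)$ there is $\ell_0=\ell_0(n,\varepsilon)$ such that \eqref{eq:hyp} with $\ell\ge\ell_0$ implies $|H(x)|\le\varepsilon\rho(x)^2$.
\end{lemma}

\begin{proof}
Normalize so that $u(x)=1$, and suppose that $|H(x)|>\varepsilon$. Put
\[
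b=\varepsilon^q/8,\qquad F=|H|^q-4bu.
\]
Then $F(x)>4b$ and $F\le4^qu^{2q/n}-4bu$. Since $2q/n<1$, there are $M>0$ and $\lambda\ge1$, depending only on $n$ and $\varepsilon$, such that $F\le M$ everywhere and $u<\lambda$ on $\{F>0\}$. On $\{F>0\}$ we have $H\ne0$, so Proposition~\ref{prop:Kato} and \eqref{eq:super} give $\Delta F\ge-4b\lambda^2/\ell$.

Let $L$ be a positive integer and suppose that $\ell\ge4\lambda^2(L+1)^2$. Lemma~\ref{lem:increment} provides a function $\eta$ satisfying \eqref{eq:eta}, with $A$ independent of $L$. On $\supp\eta$ we have $b^{1/q}\le|H|\le4\lambda$. Integrating by parts, and then applying \eqref{eq:Caccioppoli} to the entries of $H$, we obtain
\begin{align*}
\frac{b^{2/q}}{A}\le\int\eta^4|H|^2&=-\sum_{\alpha,\beta}\int Z_\alpha\bigl(\eta^4\overline{H_{\alpha\beta}}\bigr)\,\bar Z_\beta h\\
&\le C\|\eta\nabla h\|_{L^2}\bigl(\|\eta\nabla H\|_{L^2}+\bigl\||H|\nabla\eta\bigr\|_{L^2}\bigr)\le\frac{C\lambda A}{\sqrt L}.
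\end{align*}
This is impossible if $L$ is large in terms of $n$ and $\varepsilon$. Fix such an $L$ and take $\ell_0=4\lambda^2(L+1)^2$.
\end{proof}

We pass from $H$ to $\nabla h$ by means of right-invariant vector fields, which commute with $\Delta$; compare \cite{Gar22}.

\begin{lemma}\label{lem:gradient}
There is $\ell_1=\ell_1(n)$ such that \eqref{eq:hyp} with $\ell\ge\ell_1$ implies $\calD h(x)<1$.
\end{lemma}

\begin{proof}
We first fix the constants. Let $b=1/8$. Since $n\ge2$, there are $M>0$ and $\lambda\ge1$ such that the function $2s^{1/n}-(1+s)/8$ is at most $M$ for $s\ge0$ and is non-positive for $s\ge\lambda$. Let $A$ be the constant of Lemma~\ref{lem:increment}, choose an integer $L>A^2/b^2$, and put
\[
\varepsilon=\frac1{32(L+1)},\qquad\ell_1=4\lambda^2(L+1)^2+\ell_0(n,\varepsilon).
\]

Normalize so that $\Psi(x)=0$ and $u(x)=1$, and suppose that $\calD h(x)\ge1$. Lemma~\ref{lem:Hessian} applies at every point of $\calU=\{\sigma_x<L+1\}$, so $|H|\le\varepsilon u^{2/n}$ on $\calU$. In particular $|\nabla h(x)|\ge1$.

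The vector fields $X_\alpha-4(\Ima z^\alpha)T$ and $Y_\alpha+4(\Rea z^\alpha)T$ are right-invariant. Choose a linear combination $V$ of them, with a unit vector of real coefficients, such that $Vh(x)=|\nabla h(x)|$. The function $Vh$ is harmonic. Since $|Th|\le|H|$ and $u^{2/n}\le1+u$, on $\calU$ we have
\[
|Vh|\le|\nabla h|+4|z||Th|\le|\nabla h|+\frac{1+u}8.
\]
Put $F=Vh-(1+u)/4$. Then $F(x)\ge4b$ and
\[
F\le|\nabla h|-\frac{1+u}8\le2u^{1/n}-\frac{1+u}8.
\]
Hence $F\le M$, and on $\{F>0\}$ we have $u<\lambda$ and $\Delta F\ge-\lambda^2/(4\ell)\ge-b(L+1)^{-2}$. Let $\eta$ be given by Lemma~\ref{lem:increment}. On $\supp\eta$ we have $|\nabla h|\ge F\ge b$, so
\[
\frac{b^2}A\le b^2\int\eta^4\le\int\eta^2|\nabla h|^2\le\frac AL.
\]
This contradicts the choice of $L$.
\end{proof}

A point selection removes the a priori bound on $\calD h$.

\begin{proposition}\label{prop:gradient}
Let $x\in N'$ and suppose that $B=B(x,2\ell_1+1)$ is tame. Let $h$ be harmonic on $B\cap N'$ with $|h|\le10$, and suppose that $\calD h$ tends to zero at each pole in $B$. Then $|\nabla h(x)|<\rho(x)$.
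\end{proposition}

\begin{proof}
Extend $\calD h$ continuously by zero to the poles, and suppose that $\calD h(x)\ge1$. Let $y$ be a maximum point of $(2\ell_1-d(x,\cdot))\,\calD h$ on the closure of $B(x,2\ell_1)$. Put $a=\calD h(y)$ and $s=\ell_1-d(x,y)/2$. Then $y\in N'$, $a\ge1$, and $as\ge\ell_1$, and $\calD h\le2a$ on $B(y,s)$. Replace $\theta$ by $a^2\theta$. The ball $B(y,s)$ becomes a tame ball of radius $as\ge\ell_1$ on which $\calD h\le2$, while $\calD h(y)=1$. This contradicts Lemma~\ref{lem:gradient}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:local}}\label{sec:proof}

We first show that injectivity at unit scale on a large ball improves itself.

\begin{proposition}\label{prop:improve}
If $B(y,\nu)$ is tame and $\nu\ge2\ell_1+6$, then $\Phi$ is injective on $B(y,5)$.
\end{proposition}

\begin{proof}
Suppose that $p,p'\in B(y,5)$ are distinct and $\Phi(p)=\Phi(p')$. Tameness does not depend on the Cayley transform, so we may take $\infty=\Phi(p)$. The ball $B=B(y,\nu)$ contains finitely many poles $p_1=p,\ p_2=p',\ \dots,\ p_k$. For large $a$ they have neighborhoods $E_1,\dots,E_k$, with disjoint closures contained in $B$, such that $\Psi$ maps each $E_j\setminus\{p_j\}$ diffeomorphically onto $\{\|\xi\|>a\}$. On $B\cap N'$ define
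\[
v_-=\begin{cases}1-(a/\|\Psi\|)^{2n}&\text{on }E_1,\\0&\text{elsewhere},\end{cases}
\qquad
v_+=\begin{cases}(a/\|\Psi\|)^{2n}&\text{on }E_2\cup\dots\cup E_k,\\1&\text{elsewhere}.\end{cases}
\]
Then $v_-$ is subharmonic, $v_+$ is superharmonic, and $0\le v_-\le v_+\le1$. By Perron's method, the supremum $v$ of all continuous subharmonic functions below $v_+$ is harmonic, and $v_-\le v\le v_+$. Thus $v$ tends to $1$ at $p$ and to $0$ at the other poles.

Let $h=20v-10$. Near each pole, $h$ differs from a constant by $O(\|\Psi\|^{-2n})$. Interior estimates on the balls $K(\xi,\|\xi\|/2)$ give
\[
|\nabla h|=O(\|\Psi\|^{-2n-1}),\qquad|H|=O(\|\Psi\|^{-2n-2}).
\]
Since $\rho$ is comparable to $\|\Psi\|^{-2}$ there, $\calD h=O(\|\Psi\|^{1-n})$ tends to zero at each pole. Proposition~\ref{prop:gradient} therefore applies at every point of $B(y,5)\cap N'$, and it gives $|\nabla v|\le\rho/20$ on this set.

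Join $p$ to $p'$ through $y$ by a horizontal curve in $B(y,5)$ of length less than $10$. Let $\gamma$ be the part of this curve between its last visit to $p$ and its next visit to a pole. Then
\[
1\le\int_\gamma|\nabla v||\gamma'|\le\frac1{20}\int_\gamma\rho|\gamma'|<\frac12,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
For $x\in B(o,\ell)$, put $e(x)=\ell-d(o,x)$, and let $\iota(x)$ be the largest $r\le e(x)$ such that $\Phi$ is injective on $B(x,r)$. Since $B(o,\ell)$ has compact closure, there is $r_0>0$ with $\iota\ge\min\{r_0,e\}$. Hence
\[
\nu=\sup_{B(o,\ell)}\frac e\iota
\]
is finite. We claim that $\nu<2\ell_1+6$. Since $\iota(o)\ge\ell/\nu$, the claim proves the theorem with $c_n=1/(2\ell_1+6)$.

Suppose that $\nu\ge2\ell_1+6$, and choose $y$ with $e(y)/\iota(y)>\nu/2$. The hypotheses and the number $\nu$ are invariant under scaling of $\theta$, so we may assume that $\iota(y)=4$. Then $\ell\ge e(y)>2\nu$, and so $R_\theta\ge-1/\nu$ on $B(o,\ell)$. For $x\in B(y,\nu)$ we have $e(x)>\nu$, whence $\iota(x)\ge e(x)/\nu>1$. Thus $B(y,\nu)$ is tame. By Proposition~\ref{prop:improve}, $\Phi$ is injective on $B(y,5)$. Since $e(y)>5$, this contradicts $\iota(y)=4$.
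\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every ball has compact closure and $R_\theta\ge0$. Apply Theorem~\ref{thm:local} and let $\ell\to\infty$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Uniformization}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The lift of $\theta$ to the universal cover is complete. By Theorem~\ref{thm:main}, the developing map identifies the universal cover with a domain $\Omega=S^{2n+1}\setminus\Lambda$. The deck transformations extend to a subgroup $\Gamma$ of $PU(n+1,1)$, which is discrete because it acts properly discontinuously on $\Omega$. Choose $\infty\in\Omega$, so that $\Lambda$ is a compact subset of $\bbH$, and write the lift of $\theta$ as $u^{2/n}\Theta$ on $\bbH\setminus\Lambda$. Then $u$ is superharmonic, and every point of $\Omega$ is admissible.

(1) Suppose that $x_j\in\bbH\setminus\Lambda$ converges to a point of $\Lambda$ and that $u(x_j)$ is bounded. After a dilation, $u(x_j)\le1$. Balls have compact closure in $\Omega$, so after passing to a subsequence we have $d(x_i,x_j)\ge1$ for $i\ne j$. The sets $\{\sigma_{x_j}<1/4\}$ are then disjoint and lie in a bounded subset of $\bbH$. By Lemma~\ref{lem:volume} their measures are bounded below, which is impossible. Hence $u\to\infty$ at $\Lambda$. The ratio $w/u$ is smooth and positive on $\bbH$, so (1) follows.

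(2) By (1), the function $\min\{u,k\}$, extended by $k$ on $\Lambda$, is superharmonic on $\bbH$ for each $k>0$. Letting $k\to\infty$, we see that $u$, extended by $+\infty$, is superharmonic on $\bbH$. In particular, $u$ is locally integrable and $\mu=-\Delta u$ is a Radon measure.

Fix $\xi\in\Lambda$ and $o\in\bbH\setminus\Lambda$. Let $f_k=\min\{d(o,\cdot),k\}$, extended by $k$ on $\Lambda$. By completeness, $f_k=k$ near $\Lambda$. Thus $f_k$ is locally Lipschitz on $\bbH$, and $|\nabla f_k|\le u^{1/n}$. We use the Poincar\'e inequality~\cite{Jer86}
\[
\avg_{K(\xi,r)}\Bigl|f-\avg_{K(\xi,r)}f\Bigr|\le Cr\avg_{K(\xi,Cr)}|\nabla f|,
\]
where $\avg$ denotes the mean value. The $f_k$ are uniformly bounded near $o$, so this inequality on a large ball bounds their means over $K(\xi,1)$ uniformly in $k$. Summing it over dyadic radii and using H\"older's inequality, we get
\[
k=f_k(\xi)\le C'+C\sum_{j\ge0}2^{-j}\Bigl(\avg_{K(\xi,2^{-j})}u\Bigr)^{1/n}
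\]
with $C'$ independent of $k$. Therefore the series diverges.

Let $n<s<2n$, and suppose that $\mu(K(\xi,r))=O(r^s)$ as $r\to0$. Then the Riesz representation gives $\avg_{K(\xi,r)}u=O(r^{s-2n})$. The terms of the series are then $O(2^{-j(s-n)/n})$, so it converges, a contradiction. Hence
\[
\limsup_{r\to0}r^{-s}\mu(K(\xi,r))=\infty\quad\text{for every }\xi\in\Lambda.
\]
By the Vitali covering lemma, $\Lambda$ has zero $s$-dimensional Hausdorff measure. Letting $s\to n$ proves (2).

(3) The Euclidean distance is locally bounded by a multiple of the gauge distance. So the Euclidean Hausdorff dimension of $\Lambda\subset\bbR^{2n+1}$ is also at most $n$. Let $2\le k\le n-1$. Any map $S^k\to\Omega$ is homotopic to a smooth map that avoids $\infty$, and the latter extends to a smooth map $g\colon D^{k+1}\to\bbR^{2n+1}$. The set of differences $\Lambda-g(D^{k+1})$ has Euclidean Hausdorff dimension at most $n+k+1\le2n$. Hence arbitrarily small Euclidean translates of $g$ avoid $\Lambda$, and $\pi_k(N)=\pi_k(\Omega)=0$.
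\end{proof}

\subsection{Positive mass theorem}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Write $N=\Omega/\Gamma$ as in Theorem~\ref{thm:structure}. The given open set is simply connected, so it lifts to an open set $E\subset\Omega$ whose $\Gamma$-translates are disjoint. The given coordinates on $E$ are the restriction of a Cayley transform, and in these coordinates $E=\{\|\xi\|>a\}$. Write the lift of $\theta$ as $u^{2/n}\Theta$ on $\Omega\cap\bbH$. Since $u\to1$ at infinity, $\infty\notin\Omega$. As in the preceding proof, $u$ extends by $+\infty$ to a superharmonic function on $\bbH$. The minimum principle gives $u\ge1$, so $m\ge0$.

If $u\not\equiv1$, then $u>1$ everywhere by the strong minimum principle. Comparison of $u-1$ with a small positive multiple of $\|\xi\|^{-2n}$ on $\{\|\xi\|\ge2a\}$ then gives $m>0$. So $m=0$ implies $u\equiv1$ and $\Omega=\bbH$. In that case every $\Gamma$-translate of $E$ has compact complement in $\bbH$, and hence meets $E$. Thus $\Gamma$ is trivial.
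\end{proof}

\section{Examples}\label{sec:examples}

The following contact form on the complement of a real sphere is of the type considered by Nayatani~\cite{Nay99}. We verify its properties directly.

\begin{proposition}\label{prop:example}
Let $n\ge1$, let $\Pi=\{(t,z)\in\bbH: t=0,\ \Ima z=0\}$, and put
\[
f=t+i(|z|^2-z\cdot z)=t+2\Rea z\cdot\Ima z+2i|\Ima z|^2.
\]
Then $\theta=|f|^{-1}\Theta$ is a complete contact form on $\bbH\setminus\Pi$ with $R_\theta=0$. Consequently, Theorems~\ref{thm:main} and~\ref{thm:local} fail for $n=1$, and parts {\rm(2)} and {\rm(3)} of Theorem~\ref{thm:structure} are sharp for every $n\ge2$.
\end{proposition}

\begin{proof}
The zero set of $f$ is $\Pi$, and we have $\bar Z_\alpha f=0$, $Z_\alpha f=4\Ima z^\alpha$, and $\Delta f=4in$. For $g=\log|f|^2$ it follows that
\[
\Delta g=\frac{16n|\Ima z|^2}{|f|^2},\qquad|\nabla g|^2=\frac{64|\Ima z|^2}{|f|^2}.
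\]
Hence $u=|f|^{-n/2}=e^{-ng/4}$ is harmonic, and $R_\theta=0$.

Since $|f|\ge2|\Ima z|^2$, we have $|\nabla g|^2\le32/|f|=32\rho^2$. So $g$ is bounded on each ball of $\theta$. Such a ball therefore stays away from $\Pi$ and is bounded in $\bbH$. Thus it has compact closure in $\bbH\setminus\Pi$, and $\theta$ is complete.

The domain $\bbH\setminus\Pi$ is homotopy equivalent to $S^n$. For $n=1$, its connected double cover is complete and scalar flat, and it admits a two-to-one CR immersion into $S^3$. For $n\ge2$, the domain is simply connected, its $n$-th homotopy group is non-trivial, and its complement $\Pi\cup\{\infty\}$ satisfies $\dim_H(\Pi\cup\{\infty\})=n$.
\end{proof}

Finally, a negative lower bound for $R_\theta$ does not give global injectivity in any dimension. The complement of the complex sphere $S^{2n+1}\cap\{z^{n+1}=0\}$ has infinite cyclic fundamental group, and it carries a complete contact form with constant negative scalar curvature~\cite{Nay99}. Its universal cover has a non-injective developing map. Scaling this contact form shows that the radius $c_n\ell$ in Theorem~\ref{thm:local} has the correct order even for complete manifolds.

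\end{document}
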